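# Stable anomalous extinction for Sobolev-supercritical fast diffusion on bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study extinction for the Dirichlet problem for $u_t=\Delta u^m$ in the whole range $0<m<\frac{n-2}{n+2}$. On every smooth bounded domain there is a nonempty open set of data whose solutions collapse to one point with King's anomalous exponents. These solutions converge, uniformly in relative error and at a power rate, to King's self-similar solution matched to the Green function. The set is dense in the energy space, and in a ball it contains all radial data. We also show that separable extinction, which is universal for $m>\frac{n-2}{n+2}$, is non-generic on every domain once $m\le\frac{n-2}{n+2}$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a smooth bounded domain and let $0<m<1$. Bounded solutions of

$$u_t=\Delta u^m\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad u(\cdot,0)=u_0\ge0 \tag{1.1}$$

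vanish identically at a finite time $T$. The problem, going back to Berryman and Holland, is to describe how. Put

$$m_s=\frac{n-2}{n+2},\qquad p=\frac1m,\qquad \omega=\frac1{1-m},\qquad \sigma=2m\omega,\qquad q_*=\frac{n(1-m)}2 .$$

We call the extinction *separable* if, for some positive classical solution $S$ of $-\Delta S=\omega S^p$ with $S|_{\partial\Omega}=0$,

$$\sup_\Omega\Big|\frac{u^m(\cdot,t)}{(T-t)^{m\omega}S}-1\Big|\to0\qquad(t\uparrow T). \tag{1.2}$$

### Previous results

**The range $m>m_s$.** Extinction is always separable, by work of Berryman–Holland, Feireisl–Simondon and Bonforte–Grillo–Vázquez [BH, FS, BGV]. Bonforte and Figalli [BF1] found the sharp rate in (1.2) on generic domains. Choi, McCann and Seis [CMS] proved a dichotomy for the rate on all domains. See [CS, AIM] for refinements.

**The case $m=m_s$.** Bubbling with logarithmic corrections was found by Galaktionov–King [GK] and constructed by Sire–Wei–Zheng [SWZ]. Jin and Xiong [JX2] classified the dynamics below the two-bubble energy.

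**The range $m<m_s$.** Pohozaev's identity excludes (1.2) in star-shaped domains. Bonforte and Figalli [BF2] proved upper and lower bounds, which do not match in time, and some qualitative asymptotics. They describe the latter as essentially the only results available in this range. To my knowledge, no profile or exact extinction rate had been established even in a ball.

**The whole space.** King [K] discovered a self-similar solution of the second kind, and Peletier and Zhang [PZ] proved its existence and uniqueness. Galaktionov and Peletier [GP] proved convergence to it for a class of radial solutions of the Cauchy problem. Without symmetry, I know of such a result only for $m=m_s$, by del Pino and Sáez [dPS].

We use the following statement from [PZ]. *For $0<m<\frac{n-2}n$ there are unique $\alpha,\beta$ with $(1-m)\alpha+2\beta=1$ and a unique smooth positive radial $F$ such that*

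$$\Delta F^m+\alpha F-\beta\, y\cdot\nabla F=0,\qquad F(0)=1,\qquad F^m\asymp\langle y\rangle^{2-n}. \tag{1.3}$$

Here $\langle y\rangle=(1+|y|^2)^{1/2}$. For $P=(\lambda,z,T)$, King's solutions are

$$U(x,t)=(-t)^\alpha F\big(x/(-t)^\beta\big),\qquad U_P(x,t)=\lambda^{-2\omega}\,U\Big(\frac{x-z}\lambda,\,t-T\Big).$$

### New results

From now on $0<m<m_s$. Initial data are nonzero elements of the nonnegative cone $L^q_+(\Omega)$ for some $q>q_*$. Let $\Gamma$ be the fundamental solution of $-\Delta$ and $G$ the Green function of $\Omega$. Put $K(x,z)=G(x,z)/\Gamma(x-z)$ and $K(z,z)=1$.

**Definition.** A solution with extinction time $T$, or its datum, is of *King type* if there is $P=(\lambda,z,T)$ with $\lambda>0$ and $z\in\Omega$ such that

$$E(t):=\sup_{x\in\Omega}\Big|\frac{u^m(x,t)}{U_P^m(x,t)\,K(x,z)}-1\Big|\to0\qquad(t\uparrow T).$$

The solution determines $P$. We will see that $0<\alpha<\omega$ and $0<\beta<\frac12$, and that for such solutions

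$$\|u(t)\|_\infty\sim\lambda^{-2\omega}(T-t)^\alpha,\qquad u^m(x,t)\sim c\,(T-t)^{m\alpha+(n-2)\beta}G(x,z)\quad(x\ne z).$$

Thus $u$ vanishes more slowly than a separable solution at $z$, and faster everywhere else.

**Theorem 1.** *Let $n\ge3$, $0<m<m_s$, and let $\Omega$ be any smooth bounded domain.*

*(a) Every solution of King type satisfies $E(t)=O((T-t)^\nu)$, where $\nu=\nu(n,m)>0$.*

*(b) For every $q>q_*$, the data of King type form an open subset of $L^q_+(\Omega)$, on which $P$ is continuous.*

*(c) For every $1\le q<q_*$ and every $x_0\in\Omega$, the bounded data of King type with $z=x_0$ are dense in $L^q_+(\Omega)$. This includes the energy space $q=1+m$.*

King type is also stable under perturbation of the domain (Remark 5.1).

**Theorem 2.** *Let $n\ge 3$ and $0<m<m_s$. In a ball, every radial datum is of King type. Hence so is every datum, radial or not, in an open neighbourhood of the set of nonzero radial data.*

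No monotonicity or smallness is assumed here.

On some domains, such as annuli, separable solutions exist. They are exceptional.

**Theorem 3.** *Let $0<m\le m_s$ and $q_*<q<\infty$. On every smooth bounded domain, the data with separable extinction form a meagre subset of $L^q_+(\Omega)$.*

In a general domain not all data are of King type: radial data in an annulus cannot select a point $z$. I do not prove that King type is dense in $L^q_+$ for $q>q_*$.

**Method.** We work with the Green potential of $u$, as in the dual approach of Pierre and Bonforte–Vázquez (see [BF2]). The potential obeys a maximum principle that does not see the degeneracy at $\partial\Omega$. Although $F$ is not explicit, this formulation also lets us find all non-decaying modes of the linearization (Proposition 3.2). An improvement-of-flatness argument in the style of De Giorgi then gives a criterion for King type (Proposition 4.2), from which Theorems 1 and 2 follow.

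## 2. The potential

Write $v=u^m$ and $d=\operatorname{dist}(\cdot,\partial\Omega)$. We use the following standard facts, valid for $m\le m_s$; see the survey [BF2].

- The solution is unique and lies in $C([0,\infty);L^1)$. The flow satisfies the comparison principle and contracts $L^1$.
- For $q>q_*$, $\|u(t)\|_\infty$ is bounded in terms of $t>0$ and $\|u_0\|_q$, and $T\le C\|u_0\|_q^{1-m}$.
- The solution is continuous on $\overline\Omega\times(0,\infty)$, and smooth and positive in $\Omega\times(0,T)$. On compact subintervals of $(0,T)$ we have $v\asymp d$ [DKV], and $v_t$, $\nabla v$, $\nabla v_t$ are continuous up to $\partial\Omega$ [JX1].
- If the solution is defined from time $t_0$ on, then $(t-t_0)^{-\omega}u$ is nonincreasing in $t$ [BC].

The *potential* of $u$ is $w(\cdot,t)=G_\Omega u(\cdot,t)$, where $G_\Omega$ is the inverse of the Dirichlet operator $-\Delta$. We extend $u,v,w$ by zero outside $\Omega$. Then

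$$w(x,t)=\int_t^\infty v(x,s)\,ds,\qquad w_t=-v=-(-\Delta w)^m\ \text{ in }\Omega. \tag{2.1}$$

Integrating the monotonicity from [BC] gives, for $0<h<t-t_0$,

$$\Big(1+\frac h{t-t_0}\Big)^{-m\omega}\,\frac{w(t)-w(t+h)}h\le v(t)\le\Big(1-\frac h{t-t_0}\Big)^{-m\omega}\,\frac{w(t-h)-w(t)}h. \tag{2.2}$$

So pointwise estimates for $w$ yield pointwise estimates for $v$.

The difference $\psi$ of the potentials of two solutions $u_1,u_2$ satisfies, where both are positive,

$$\psi_t=a\Delta\psi,\qquad a=m\int_0^1\big(\xi u_1+(1-\xi)u_2\big)^{m-1}d\xi. \tag{2.3}$$

**Lemma 2.1.** *(i) Let $D$ be bounded and open. Let $w_1,w_2$ be continuous on $\overline D\times[t_0,t_1]$. In $D\times(t_0,t_1]$, assume they are differentiable in $t$, are $C^2$ and superharmonic in $x$, and satisfy*

$$\partial_tw_1+(-\Delta w_1)^m\le0\le\partial_tw_2+(-\Delta w_2)^m.$$

*If $w_1\le w_2$ on the parabolic boundary, then $w_1\le w_2$ everywhere.*

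*(ii) Let $w_1,w_2$ be potentials of bounded solutions on possibly different domains. One of them may be the Newtonian potential of a King solution. Let $b$ be smooth and superharmonic on $\mathbb R^n$. If $|w_1-w_2|\le b$ on $\mathbb R^n$ at some time, the same holds at later times.*

*Proof.* (i) At a positive maximum of $w_1-w_2-\delta(t-t_0)$, with $\delta>0$, we would have $-\Delta w_1\ge-\Delta w_2$. Then $\delta\le\partial_t(w_1-w_2)\le0$, which is impossible.

(ii) Outside the intersection of the two domains, one potential vanishes and the other decreases in time. So the inequality persists there. Inside the intersection apply (i), noting that $w_i+b$ is a supersolution. ∎

## 3. King's profile and its linearization

Put $r=|y|$, $f=F^m$, $\Phi=\Gamma*F$ and $\gamma=\alpha+2\beta$, so that $\gamma=1+m\alpha=\omega-\beta\sigma$. The potentials of $U$ and $U_P$ are

$$W(x,t)=(-t)^\gamma\Phi\big(x/(-t)^\beta\big),\qquad W_P(x,t)=\lambda^{-\sigma}\,W\Big(\frac{x-z}\lambda,\,t-T\Big).$$

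Since $F=O(r^{-n-2})$, Newton's formula gives

$$\Phi\asymp\langle y\rangle^{2-n},\qquad |\nabla^j\Phi|\le C\langle y\rangle^{2-n-j}\ \ (j\le2),\qquad \Phi=\|F\|_1\Gamma\cdot(1+O(r^{-2})). \tag{3.1}$$

It also gives $-r\Phi'=r^2\overline F/n$, where $\overline F(r)$ is the mean of $F$ over $B_r$. Moreover

$$f=\gamma\Phi-\beta r\Phi', \tag{3.2}$$

because both sides vanish at infinity and have the same Laplacian by (1.3). In particular $|rf'|\le Cf$, and $r^{n-2}f$ has a positive limit.

**Lemma 3.1.** *We have $\alpha,\beta>0$ and $F'<0$ on $(0,\infty)$. The function $\Phi_0=\sigma\Phi+r\Phi'$ has exactly one zero.*

*Proof.* At a critical point of $F$ we have $\Delta f=-\alpha F$. Evaluating at the maximum gives $\alpha\ge0$, and the strong maximum principle excludes $\alpha=0$. So every critical point of $r\mapsto F(r)$ is a strict local maximum. Hence $F'<0$ for $r>0$.

Multiply (1.3) by $g=\frac n{p+1}f+rf'$ and integrate. Since $\int f^pg=0$,

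$$\beta p\int f^{p-1}g^2=\Big(\frac{n-2}2-\frac n{p+1}\Big)\int|\nabla f|^2>0.$$

Thus $\beta>0$.

Now let $X=-r\Phi'/\Phi$ and $Y=r^2\Phi^{p-1}$, and let a dot denote $r\,\frac d{dr}$. By (3.2) and $-\Delta\Phi=f^p$,

$$\dot X=(\gamma+\beta X)^p\,(Y-N(X)),\qquad \dot Y=(p-1)Y(\sigma-X),\qquad N(X)=\frac{X(n-2-X)}{(\gamma+\beta X)^p}.$$

Newton's formula shows that $0<X<n-2$, that $X(0+)=0$ and $X(\infty)=n-2$, and that $\dot X>0$ for small $r$. Since $\Phi_0=(\sigma-X)\Phi$ and $0<\sigma<n-2$, it suffices to prove that $\dot X$ never vanishes.

The orbit contains no equilibrium. So at any zero of $\dot X$ we have $\ddot X=(\gamma+\beta X)^p\dot Y\ne0$. Suppose $r_0$ is the first zero; it is then a strict local maximum of $X$. Let $r_2>r_0$ be the first radius with $X(r_2)=X(r_0)$, and let $r_1$ be the last zero of $\dot X$ in $(r_0,r_2)$.

The arcs $0<r\le r_0$ and $r_1\le r\le r_2$ give continuous graphs $Y=Y_1(X)$ and $Y=Y_2(X)$ over $[X(r_1),X(r_0)]$. At the left endpoint $Y_1>N=Y_2$. At the right endpoint $Y_1=N\le Y_2$. So the arcs meet and the orbit is periodic, contradicting $X\to n-2$. ∎

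The linearization of (2.1) at $W$ is

$$\psi_t=mU^{m-1}\Delta\psi. \tag{3.3}$$

Set $\mathcal R_t\psi(y)=(-t)^{-\gamma}\psi((-t)^\beta y,t)$. With $t=-e^{-s}$, the function $\phi(s)=\mathcal R_t\psi$ solves $\phi_s=\mathcal L\phi$, where

$$\mathcal L\phi=A\Delta\phi-\beta y\cdot\nabla\phi+\gamma\phi=\frac A\rho\operatorname{div}(\rho\nabla\phi)+\gamma\phi,$$

$$A=mF^{m-1},\qquad \rho=\exp\Big(-\beta\int_0^r\frac{\xi\,d\xi}{A(\xi)}\Big).$$

Since $(n-2)(p-1)>4$, we have $A\ge c\langle y\rangle^4$, and therefore $\rho\asymp1$. By the Hardy inequality and Rellich's theorem, $\dot H^1(\mathbb R^n)$ embeds compactly in $\mathcal H=L^2(\rho A^{-1}dy)$. So the form

$$\mathcal E(\phi)=\gamma\|\phi\|_{\mathcal H}^2-\int\rho|\nabla\phi|^2,\qquad \phi\in\dot H^1,$$

realizes $\mathcal L$ as a self-adjoint operator on $\mathcal H$ with discrete spectrum tending to $-\infty$.

**Proposition 3.2.** *The eigenfunctions of $\mathcal L$ with nonnegative eigenvalue are spanned by $f$ (eigenvalue $1$), $\partial_1\Phi,\dots,\partial_n\Phi$ (eigenvalue $\beta$), and $\Phi_0$ (eigenvalue $0$). All other eigenvalues are at most $-\mu_0$, for some $\mu_0>0$.*

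*Proof.* The listed functions lie in $\dot H^1$. They are eigenfunctions because the symmetries of (2.1) produce the solutions $-W_t$, $\partial_iW$ and $\sigma W+x\cdot\nabla W$ of (3.3).

Let $\mu_{j,1}>\mu_{j,2}>\cdots$ be the eigenvalues of the radial problem for spherical harmonics of degree $j$. They are simple, because the solutions of the ODE that are regular at $0$ form a line. The first eigenfunction is the only one of constant sign. By min–max, $\mu_{j,i}$ is strictly decreasing in $j$.

*Degree 0.* Since $f>0$, we have $\mu_{0,1}=1$. Let $r_*$ be the zero of $\Phi_0$. On each side of $r_*$, $\Phi_0$ is a Dirichlet eigenfunction of constant sign, hence the principal one. So $\mathcal E\le0$ on radial functions vanishing at $r_*$. This subspace has codimension one, so $\mu_{0,2}\le0$. As $0$ is an eigenvalue, $\mu_{0,2}=0$.

*Degree 1.* Since $\Phi'<0$, we have $\mu_{1,1}=\beta$. Also $\mu_{1,2}<\mu_{0,2}=0$.

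*Degrees $j\ge2$.* It suffices to show $\mu_{2,1}<0$. By (3.2), $\mathcal L\Phi=(1-m)f$. So the function $g=-r\Phi'=\sigma\Phi-\Phi_0$, which is positive for $r>0$, satisfies

$$\mathcal Lg=\sigma(1-m)f=2AF.$$

Let $\Xi$ be a spherical harmonic of degree two. Then $g\Xi$ is smooth, lies in $\dot H^1$, and

$$\mathcal L(g\Xi)=\Big(2AF-\frac{2nA}{r^2}\,g\Big)\Xi=2A\,(F-\overline F)\,\Xi .$$

Since $F$ is strictly decreasing, $F<\overline F$. Pair this identity with the first eigenfunction $\varphi\Xi$, where $\varphi>0$. The pairing is legitimate because $F-\overline F=O(\langle y\rangle^{-n})$ lies in $L^{2n/(n+2)}$. We get

$$\mu_{2,1}\int\varphi\, g\,\Xi^2\,\frac\rho A=2\int\rho\,\varphi\,(F-\overline F)\,\Xi^2<0.\qquad∎$$

Fix $\kappa=n-2-m_s=(n+1)m_s$. Then

$$\tfrac{n-2}2<\kappa<n-2,\qquad \kappa p>n+1,\qquad \kappa(p-1)>2.$$

In Sections 3–6 we use the norm

$$\|\phi\|=\sup_{\mathbb R^n}\,\langle y\rangle^\kappa|\phi(y)|.$$

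The function $\langle y\rangle^{-\kappa}$ is superharmonic and lies in $\mathcal H$. Also $-\Delta r^{-\kappa}=\kappa m_s\,r^{-\kappa-2}$.

**Lemma 3.3.** *There is $C_0=C_0(n,m)$ with the following property. Let $\psi$ be a smooth solution of (3.3) on $\mathbb R^n\times(-1,0)$ with $\|\psi(t)\|\le1$. Then there is $c=(c_0,c',c'')\in\mathbb R\times\mathbb R^n\times\mathbb R$ with $|c|\le C_0$ such that*

$$\zeta=c_0(\sigma W+x\cdot\nabla W)+c'\cdot\nabla W+c''W_t$$

*satisfies $\|\mathcal R_t(\psi-\zeta)\|\le C_0(-t)^{\mu_0}$ for $-\frac14\le t<0$.*

*Proof.* Let $\phi(s)=\mathcal R_t\psi$ as above, and let $\chi_R$ be a cutoff at radius $R$. Test the equation with $\chi_R^2\phi\rho/A$. The error term $\int\rho\phi^2|\nabla\chi_R|^2$ is $O(R^{n-2-2\kappa})$, locally uniformly in $s$, and so tends to zero. Hence $\phi\in L^2_{\rm loc}(\dot H^1)$ is a variational solution, and it is given by its eigenfunction expansion.

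By Proposition 3.2, the part of this expansion with nonnegative eigenvalues is $\mathcal R_t\zeta$ for some bounded $c$. The remainder $\phi^\perp$ satisfies $\|\phi^\perp(s)\|_{\mathcal H}\le Ce^{-\mu_0s}$. Interior estimates give $|\phi^\perp|\le C_Le^{-\mu_0s}$ on $\overline B_L$ for $s\ge1$.

For $b=e^{-\mu_0s}r^{-\kappa}$ we have

$$b_s-\mathcal Lb=\big(\kappa m_sAr^{-2}-\mu_0-\beta\kappa-\gamma\big)b>0\qquad(r\ge L),$$

if $L$ is fixed large. Also $\|\phi^\perp(1)\|\le C$, and $\phi^\perp\to0$ at infinity, locally uniformly in $s$. The maximum principle gives $|\phi^\perp|\le Cb$ for $r\ge L$ and $s\ge1$. ∎

## 4. A criterion for King type

For any $P=(\lambda,z,T)$ with $\lambda>0$, and any $\tau>0$, define

$$w^{P,\tau}(x,t)=\lambda^\sigma\tau^{-\gamma}\,w(z+\lambda\tau^\beta x,\;T+\tau t).$$

This is the potential of a solution on the rescaled domain. The rescaling preserves King type, and $(W_P)^{P,\tau}=W$. Rescalings compose by

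$$(w^{P,\tau})^{P',\tau'}=w^{P'',\tau\tau'},\qquad P''=(\lambda\lambda',\;z+\lambda\tau^\beta z',\;T+\tau T'). \tag{4.1}$$

Let $P_0=(1,0,0)$. By (3.1), the first two derivatives of $P\mapsto W_P(\cdot,t)$ are bounded in $\|\cdot\|$ for $P$ near $P_0$, uniformly for $t$ in compact subsets of $(-\infty,0)$.

We call the potential $w$ of a bounded solution on $\Omega\times[-1,\infty)$ *$\varepsilon$-flat* if

$$\|w(\cdot,-1)-\Phi\|\le\varepsilon\qquad\text{and}\qquad \overline B_{\varepsilon^{-10}}\subset\Omega.$$

By Lemma 2.1(ii), an $\varepsilon$-flat potential satisfies

$$\|w(t)-W(t)\|\le\varepsilon\qquad(-1\le t<0). \tag{4.2}$$

**Lemma 4.1.** *There are $\theta\in(0,\frac18)$ and $\varepsilon_0>0$, depending only on $n,m$, with the following property. If $w$ is $\varepsilon$-flat and $\varepsilon\le\varepsilon_0$, then $w^{P,\theta}$ is $\frac\varepsilon2$-flat for some $P$ with $|P-P_0|\le C_0\varepsilon$.*

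*Proof.* Fix $\theta<\frac18$ with $C_0\theta^{\mu_0}\le\frac14$ and $\theta^{-\beta}\ge2^{11}$. The second condition can be met because $\beta>0$. It ensures that the rescaled domain contains the required ball when $\varepsilon$ is small.

Suppose the lemma fails for $\varepsilon_k$-flat potentials $w_k$ on domains $\Omega_k$, with $\varepsilon_k\to0$. Put $\psi_k=(w_k-W)/\varepsilon_k$. By (4.2), $\|\psi_k(t)\|\le1$.

*Local convergence.* By (4.2) and (2.2) with $h=\sqrt{\varepsilon_k}$, we have $u_k\to U$ locally uniformly in $\mathbb R^n\times(-1,0)$. So $\psi_k$ solves (2.3) with coefficients $a_k\to mU^{m-1}$ locally uniformly. By interior $W^{2,1}_q$ estimates, a subsequence of $\psi_k$ converges locally uniformly to a smooth solution $\psi$ of (3.3), with $\|\psi(t)\|\le1$.

*The tails.* For $-\frac12\le t\le-\frac\theta2$, (2.2) with $h=\frac14$ gives $v_k\le C\langle x\rangle^{-\kappa}$. The same bound holds for $U^m$. Hence $a_k\ge c\langle x\rangle^{\kappa(p-1)}$ in $\Omega_k$.

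Let $N>0$. Since $\kappa(p-1)>2$, there is $L$, independent of $k$, with $\kappa m_sa_k\ge N|x|^2$ for $|x|\ge L$. Then

$$b=\big(e^{-N(t+1/2)}+C\varepsilon_k\big)|x|^{-\kappa}+L^{m_s}|x|^{2-n}$$

satisfies $b_t\ge a_k\Delta b$ in $\Omega_k\setminus B_L$. It dominates $|\psi_k|$ at $t=-\frac12$ and on $|x|=L$. For suitable $C$ it also dominates $|\psi_k|$ outside $\Omega_k$. Indeed, there $|x|\ge\varepsilon_k^{-10}$, and since $m_s\ge\frac15$,

$$|\psi_k|=W/\varepsilon_k\le C\varepsilon_k^{10m_s-1}|x|^{-\kappa}\le C\varepsilon_k|x|^{-\kappa}.$$

By the maximum principle, for $t\in I=[-2\theta,-\theta/2]$ and $|x|\ge L$,

$$|x|^\kappa|\psi_k|\le e^{-N/4}+C\varepsilon_k+(L/|x|)^{m_s}.$$

Since $N$ is arbitrary, $\sup_I\|\psi_k(t)-\psi(t)\|\to0$, and $t\mapsto\psi(t)$ is norm continuous on $I$.

*Choice of parameters.* Take $c$ and $\zeta$ from Lemma 3.3. Set $P_k=(\lambda_k,z_k,T_k)=P_0-\varepsilon_kc$. Then $W_{P_k}=W+\varepsilon_k\zeta+O(\varepsilon_k^2)$ in norm, uniformly on $I$. Hence

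$$\varepsilon_k^{-1}(w_k-W_{P_k})(T_k-\theta)\to(\psi-\zeta)(-\theta)\quad\text{in norm}.$$

After rescaling,

$$\varepsilon_k^{-1}\big\|w_k^{P_k,\theta}(-1)-\Phi\big\|\to\|\mathcal R_{-\theta}(\psi-\zeta)\|\le C_0\theta^{\mu_0}\le\tfrac14.$$

This contradicts the choice of $w_k$. ∎

**Proposition 4.2.** *If $\varepsilon_0$ is small enough, every $\varepsilon$-flat solution with $\varepsilon\le\varepsilon_0$ is of King type. Moreover $|P-P_0|\le C(n,m)\varepsilon$ and $E(t)=O((T-t)^\nu)$, with $\nu=\nu(n,m)>0$.*

*Proof.* **Step 1: iteration.** Lemma 4.1 and (4.1) give $P_k=(\lambda_k,z_k,T_k)$ such that $w^{P_k,\theta^k}$ is $2^{-k}\varepsilon$-flat. They also show that $P_k$ converges to some $P=(\lambda,z,T)$, with

$$|\lambda/\lambda_k-1|+\theta^{-k\beta}|z-z_k|+\theta^{-k}|T-T_k|\le C2^{-k}\varepsilon.$$

In particular $|P-P_0|\le C\varepsilon$ and $z\in\Omega$.

Let $k$ be large and $T-t\in[\theta^{k+1}/2,\theta^k/2]$. Then $t'=(t-T_k)/\theta^k$ lies in $[-1,-\theta/4]$. At time $t'$, both $w^{P_k,\theta^k}$ and $(W_P)^{P_k,\theta^k}$ are within $C2^{-k}$ of $W$ in norm. This follows from (4.2) for the first, and from the last display for the second.

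Define $\mu>0$ by $\theta^\mu=\frac12$. Replace $w$ by $w^{P,1}$, so that $P=P_0$. Write $\tau=-t$, $\ell=\tau^\beta$ and $y=x/\ell$. From here on, constants may depend on the solution. We have shown that for small $\tau$

$$|w-W|\le C\tau^{\gamma+\mu}\langle y\rangle^{-\kappa}\quad\text{on }\mathbb R^n. \tag{4.3}$$

In particular the extinction time is now $0$.

**Step 2: the density.** Let $V=U^m=-W_t$. Then $W\asymp\tau V$ and $|V_t|\le CV/\tau$. Applying (2.2) with $h=\tau^{1+\mu/2}$ and using (4.3) gives

$$|v-V|\le C\tau^{\gamma-1+\mu/2}\langle y\rangle^{-\kappa}.$$

Since $(\gamma-1)p=\alpha$ and $\kappa p>n+1$, it follows that

$$|u-U|\le C\tau^{\alpha+\mu/2}\langle y\rangle^{-n-1}\quad\text{on }\mathbb R^n. \tag{4.4}$$

**Step 3: relative error of the potential.** Put $\nu=\frac14\min(\mu,\beta)$, $G=G(\cdot,0)$ and $K=K(\cdot,0)$. We claim that

$$w=WK\,(1+O(\tau^{2\nu}))\quad\text{uniformly in }\Omega. \tag{4.5}$$

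Let $M=\int U(x,t)\,dx\asymp\tau^\alpha\ell^n$, so that $W\asymp M(\ell+|x|)^{2-n}$. By (4.4), $\Gamma*u=W(1+O(\tau^{\mu/2}))$ on $\mathbb R^n$. The function $\Gamma*u-w$ is harmonic in $\Omega$ and is $O(M)$ on $\partial\Omega$, so it is $O(M)$ in $\Omega$. Also $K=1+O(|x|)$. This proves (4.5) for $|x|\le\sqrt\ell$.

In $D=\Omega\setminus B_{\sqrt\ell}$, (3.1) gives $WK=MG\,(1+O(\ell))$. The function $e=w-MG$ vanishes on $\partial\Omega$ and is $O(\tau^{2\nu}MG)$ on $|x|=\sqrt\ell$. By (4.4),

$$0\le-\Delta e=u\le C_1M\ell\,|x|^{-n-1}\quad\text{in }D.$$

Let $b$ be $|x|^{1-n}$ minus the harmonic function in $\Omega$ with the same boundary values. Then $\Delta b=(n-1)|x|^{-n-1}$ away from $0$. Using Hopf's lemma near $\partial\Omega$, we have $|b|\le CG/|x|$. Thus $M\ell|b|\le C\tau^{2\nu}MG$ in $D$.

Now $e$ is superharmonic and $e+C_1M\ell b$ is subharmonic in $D$. Comparing them with the harmonic functions $\mp C\tau^{2\nu}MG$ gives $|e|\le C\tau^{2\nu}MG$. This proves (4.5).

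**Step 4.** The factor $K$ does not depend on time. So (4.5) and (2.2) with $h=\tau^{1+\nu}$ give $v=VK\,(1+O(\tau^\nu))$, uniformly in $\Omega$. ∎

## 5. Proof of Theorem 1

**(a)** Let $u$ be of King type with parameter $P$. Integrating in time gives $w=(1+o(1))W_PK(\cdot,z)$ uniformly, where $K$ is extended by zero. Hence, as $\tau\to0$,

$$w^{P,\tau}(x,-1)=(1+o(1))\,\Phi(x)\,K(z+\lambda\tau^\beta x,z). \tag{5.1}$$

The last factor lies in $[0,1]$ and tends to $1$ locally uniformly. Since $\kappa<n-2$, the right side tends to $\Phi$ in norm. So for every $\varepsilon>0$, $w^{P,\tau}$ is $\varepsilon$-flat when $\tau$ is small. Proposition 4.2 gives the rate.

**(b)** Given $\varepsilon\le\varepsilon_0$, choose $\tau<\min(1,T)$ such that $w^{P,\tau}$ is $\frac\varepsilon2$-flat. Let $u_{0,i}\to u_0$ in $L^q_+$. At time $T-\tau$ the solutions converge in $L^1$ and are uniformly bounded, so their potentials converge uniformly. The supports lie in a fixed bounded set. Hence $w_i^{P,\tau}$ is $\varepsilon$-flat for large $i$. By Proposition 4.2 and (4.1), $u_i$ is of King type with $|P_i-P|\le C(1+\lambda)\varepsilon$.

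**Remark 5.1.** Let $u_0$ be bounded and of King type on $\Omega$. Let $u_{0,i}$ be bounded data on smooth domains $\Omega_i$ contained in a fixed ball, with $G_{\Omega_i}u_{0,i}\to G_\Omega u_0$ uniformly on $\mathbb R^n$. Then $u_{0,i}$ is of King type on $\Omega_i$ for large $i$. Indeed, positivity of $G_\Omega u_0$ forces $\Omega_i$ eventually to contain each compact subset of $\Omega$. Lemma 2.1(ii) with constant $b$ gives uniform convergence of the potentials at time $T-\tau$, and the proof of (b) applies.

**(c)** Fix a bounded datum $g$, with solution $u_g$, potential $w_g$ and extinction time $T_g$. Fix $\delta>0$ with $B_{2\delta}(x_0)\subset\Omega$. For $z\in\overline B_\delta(x_0)$ and $P=(\lambda,z,T_1)$, consider the datum

$$u_0=g+U_P(\cdot,0)|_\Omega.$$

For fixed $T_1$ and $q<q_*$, we have $\|u_0-g\|_q\le C\lambda^{n/q-2\omega}\to0$ as $\lambda\to0$.

Let $c_1,c_2>0$ satisfy $c_1^\omega+c_2^\omega=1$. Hölder's inequality gives $c_1\xi_1^m+c_2\xi_2^m\le(\xi_1+\xi_2)^m$ for $\xi_1,\xi_2\ge0$. Therefore $W_P(x,c_1t)+w_g(x,c_2t)$ is a supersolution of (2.1). Lemma 2.1(i) gives, for $0\le t<T_1$,

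$$W_P(x,t)-\sup_{\mathbb R^n\setminus\Omega}W_P(\cdot,0)\le w(x,t)\le W_P(x,c_1t)+w_g(x,c_2t).$$

Take $T_1\ge2T_g/c_2$, so that the last term vanishes at $t=T_1/2$. Put $R=\delta\lambda^{-1}(T_1/2)^{-\beta}$. The domain of $w^{P,T_1/2}$ contains $B_R$, and

$$(\Phi-CR^{2-n})_+\le w^{P,T_1/2}(\cdot,-1)\le W(\cdot,c_1-2).$$

Consequently

$$\|w^{P,T_1/2}(-1)-\Phi\|\le C(1-c_1)+CR^{-m_s},\qquad C=C(n,m).$$

Choose $c_1$ close to $1$, and then fix $T_1$. For all small $\lambda$ and all $z\in\overline B_\delta(x_0)$, the rescaled solution is $\varepsilon_0$-flat. So $u_0$ is of King type, and its extinction point $z_*(z)$ satisfies $|z_*(z)-z|\le C\lambda T_1^\beta<\delta$.

By (b), $z_*$ is continuous. Brouwer's theorem, applied to $z\mapsto x_0+z-z_*(z)$ on $\overline B_\delta(x_0)$, gives a $z$ with $z_*(z)=x_0$. Since bounded data are dense, (c) follows. ∎

## 6. Proof of Theorem 2

We use intersection comparison, as [GP] did for the Cauchy problem, but we apply it to potentials. We need the following form of Sturm's theorem.

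*Let $I$ be an open interval. Let $\psi$ be radial, continuous on $\overline B_R\times I$, and nowhere zero on $\partial B_R\times I$. Suppose $\psi$ is a smooth solution of $\psi_t=a\Delta\psi$ in $B_R\times I$, with $a$ smooth, radial and positive. Then the number of sign changes of $\psi(\cdot,t)$ in $[0,R]$ is finite and nonincreasing. It drops strictly across every time at which $\psi(0,t)=0$.*

For the equation $\psi_t=\Delta\psi+c\psi$ with bounded $c$, this is the zero number theorem of Chen and Poláčik [CP]. Our case reduces to theirs, locally in time and on a slightly smaller ball. In the variable $\xi=\int_0^ra^{-1/2}$ the equation becomes $\psi_t=\psi_{\xi\xi}+(\frac{n-1}\xi+b)\psi_\xi$, with $b$ smooth and odd in $\xi$. Multiplying $\psi$ by $\exp(\frac12\int_0^\xi b)$ replaces $b$ by a bounded zeroth-order term.

Let $u$ be a radial solution in $B_1$, with potential $w$. The construction in Section 5 with $g=0$ and $z=0$ gives a radial solution $\tilde u$ in $B_1$ of King type. By symmetry its extinction point is $0$.

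Shift the time origins so that both solutions are defined slightly before $t=0$. Then replace $\tilde u$ by $k^\omega\tilde u(x,t/k)$, with $k$ chosen so that both have the same extinction time $T$. Let $(\tilde\lambda,0,T)$ be the parameter of $\tilde u$, and let $\tilde w$ be its potential.

**Step 1: a persistent intersection.** Let $(w_1,w_2)$ be either $(w,\tilde w)$ or $(\tilde w,w)$. On $\overline B_\delta$ put

$$D(x,t)=\delta^{-\sigma}w_1(x/\delta,t)-w_2(x,t).$$

We claim that for all small $\delta$ and all $t\in[0,T)$, $D(0,t)>0$ and $D(\cdot,t)$ changes sign exactly once.

The first term of $D$ is the potential of a solution in $B_\delta$ with extinction time $T$. So $D$ solves (2.3), and $D<0$ on $\partial B_\delta$ for $t<T$. As $\delta\to0$, $\delta^\sigma D(\delta r,0)\to w_1(r,0)$ in $C^1[0,1]$. The limit is positive on $[0,1)$ and has negative slope at $1$. This proves the claim at $t=0$.

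By Sturm's theorem, the claim persists unless $D(\cdot,t_1)\le0$ for some $t_1<T$. In that case the strong maximum principle gives $D(\cdot,t_2)<0$ on $\overline B_\delta$ for $t_2\in(t_1,T)$. Then, for small $h>0$,

$$\delta^{-\sigma}w_1(x/\delta,t)\le w_2(x,t+h)$$

at $t=t_2$, and hence for all $t\ge t_2$ by Lemma 2.1(i). So $w_1$ vanishes at time $T-h$, a contradiction.

Applying the claim to both orderings gives

$$w(0,t)\asymp\tilde w(0,t)\asymp(T-t)^\gamma. \tag{6.1}$$

**Step 2: selection of the scale.** For each $\lambda>0$, the function $w-W_{(\lambda,0,T)}$ solves (2.3) and is negative on $\partial B_1$. So it vanishes at the origin for only finitely many $t\in[0,T)$.

Thus the continuous function $(T-t)^{-\gamma}w(0,t)$ takes each positive value finitely often. By (6.1) it has a finite positive limit, which we write as $\lambda^{-\sigma}\Phi(0)$. Let $P=(\lambda,0,T)$.

**Step 3: local convergence.** Let $\tau_k\to0$ and $w_k=w^{P,\tau_k}$. Then $w_k(0,t)\to W(0,t)$ for every $t<0$. Radial superharmonic functions are radially nonincreasing, so $w_k\le C|t|^\gamma$ by (6.1). By (2.2) with $h=|t|$, for $t$ in compact sets and large $k$,

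$$c\,\frac{w_k(x,t)}{|t|}\le v_k(x,t)\le C\,\frac{w_k(x,2t)}{|t|}. \tag{6.2}$$

So $\partial_tw_k$ and $\Delta w_k$ are locally bounded, and a subsequence converges locally uniformly on $\mathbb R^n\times(-\infty,0)$ to some $w_\infty$.

Each $w_\infty(\cdot,t)$ is nonnegative, superharmonic and positive at $0$, hence positive everywhere. By (6.2), the equations for $u_k$ are then locally uniformly parabolic. Interior regularity shows that $w_\infty$ is a smooth radial solution of $w_t=-(-\Delta w)^m$ with $-\Delta w_\infty>0$.

The difference $w_\infty-W$ solves (2.3) and vanishes at $x=0$ for all $t<0$. If it were nonzero at some $(x_1,t_1)$, this would contradict Sturm's theorem on $B_{|x_1|}$ for times near $t_1$. So $w_\infty=W$.

**Step 4: the tail.** Apply Step 1 with $(w_1,w_2)=(w,\tilde w)$, taking $\delta$ so small that $\Lambda=\tilde\lambda/(\delta\lambda)>1$. Put $\bar w(x,t)=\delta^\sigma\tilde w(\delta x,t)$. Then at each time, $w-\bar w$ changes sign exactly once in $[0,1]$, from positive to negative.

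As in (5.1), the functions $\bar w^{P,\tau_k}(\cdot,-1)$ converge locally uniformly to $\Phi_\Lambda=\Lambda^{-\sigma}\Phi(\cdot/\Lambda)$, and are bounded by $2\Phi_\Lambda$ for large $k$. At infinity $\Phi_\Lambda/\Phi\to\Lambda^{n-2-\sigma}>1$. So we can fix $L$ with $\Phi(L)<\Phi_\Lambda(L)$.

By Step 3, for large $k$ the single sign change has occurred before the rescaled radius $L$. Therefore

$$w_k(x,-1)\le2\Phi_\Lambda(x)\le C|x|^{2-n}\qquad(|x|\ge L).$$

Together with Step 3, this gives $\|w_k(-1)-\Phi\|\to0$. So $w_k$ is $\varepsilon_0$-flat for large $k$, and $u$ is of King type by Proposition 4.2. The last assertion of Theorem 2 follows from Theorem 1(b). ∎

## 7. Proof of Theorem 3

In this section $0<m\le m_s$, and $|\phi|_1^2=\int_\Omega|\nabla\phi|^2$ is the norm of $H_0^1(\Omega)$. Fix a profile $S$ as in (1.2). Let $(e_i)$ be an orthonormal basis of $H_0^1$ with $-\Delta e_i=\Lambda_iS^{p-1}e_i$ and $\Lambda_i$ nondecreasing. Then $\Lambda_1=\omega$, and $e_1$ is a multiple of $S$.

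**Step 1: $m\Lambda_2<\omega$.** We use Hersch's balancing argument [H]. It provides a map $\pi:\mathbb R^n\to\mathbb S^n$, equal to inverse stereographic projection after a translation and dilation, such that $\int_\Omega S^{p+1}\pi=0$.

Let $J$ be its conformal factor, so $|\nabla\pi|^2=nJ^2$. The positive function $J^{(n-2)/2}$ solves $-\Delta\varphi=\frac{n(n-2)}4J^2\varphi$ on $\mathbb R^n$. Hence $\frac{n(n-2)}4\int J^2S^2<|S|_1^2$.

The functions $S\pi_i$ are orthogonal to $S$ in $L^2(S^{p-1}dx)$. Therefore

$$\Lambda_2\int S^{p+1}\le\sum_i|S\pi_i|_1^2=|S|_1^2+n\int J^2S^2<\frac{n+2}{n-2}\,|S|_1^2=\frac\omega{m_s}\int S^{p+1}.$$

So the index $k$ defined by $m\Lambda_k<\omega\le m\Lambda_{k+1}$ satisfies $k\ge2$. Let $\phi_+$ be the projection of $\phi$ on $E_+=\operatorname{span}(e_1,\dots,e_k)$. Put $\phi_-=\phi-\phi_+$ and $Q(\phi)=|\phi_+|_1^2-|\phi_-|_1^2$.

**Step 2: reduction.** For a solution with extinction time $T$, set

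$$t=T(1-e^{-s}),\qquad \hat v(s)=(T-t)^{-m\omega}v(t),\qquad \hat w(s)=(T-t)^{-\omega}w(t).$$

Then $\hat w_s=-\hat v+\omega\hat w$ and $-\Delta\hat w=\hat v^p$. For integers $j\ge1$, let $\mathcal B(S,j)$ be the set of data with $|\hat v/S-1|\le\varepsilon$ for all $s\ge j$. The small constant $\varepsilon=\varepsilon(S)$ is chosen below.

The extinction time is continuous on $L^q_+$. Lower semicontinuity follows from $L^1$ contraction. Upper semicontinuity follows by applying the bound $T\le C\|u_0\|_q^{1-m}$ to nearby solutions restarted at time $T$. So $\mathcal B(S,j)$ is closed in $L^q_+\setminus\{0\}$.

The profiles form a subset of the separable space $C^1(\overline\Omega)$. By Hopf's lemma, the sets $\{S':\sup|S'/S-1|<\varepsilon(S)\}$ are relatively open, so countably many of them cover all profiles. It therefore suffices to prove that each $\mathcal B(S,j)$ has empty interior.

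**Step 3: an invariant cone.** Take two data in $\mathcal B(S,j)$, and let $\phi$ be the difference of their rescaled potentials. For $s\ge j$ it is bounded in $H_0^1$ and solves

$$\phi_s=a\Delta\phi+\omega\phi,\qquad a=mS^{1-p}(1+O(\varepsilon)).$$

If $\phi=\sum\phi_ie_i$, then $\int S^{1-p}|\Delta\phi|^2=\sum\Lambda_i\phi_i^2$. Hence, for small $\varepsilon$,

$$\frac12\frac d{ds}Q(\phi)=-\int a\big(|\Delta\phi_+|^2-|\Delta\phi_-|^2\big)+\omega Q(\phi)\ge\frac{\omega-m\Lambda_k}2\,Q(\phi).$$

Since $\phi$ is bounded,

$$Q(\phi(s))\le0\qquad\text{for all }s\ge j. \tag{7.1}$$

**Step 4: a regular interior point.** Suppose $\mathcal B(S,j)$ has nonempty interior. By density it has an interior point of the form $u_0=(\varphi_1+G_\Omega\varphi_2)^p$, with $0\le\varphi_i\in C_c^\infty(\Omega)$ and $\varphi_2\ne0$. Then $u_0^m\asymp d$ and $|\Delta u_0^m|\le Cu_0$. We claim that

$$v\asymp d\quad\text{and}\quad |u_t|\le Cu\qquad\text{on }\Omega\times[0,t_2],\ \text{ for each }t_2<T. \tag{7.2}$$

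Away from $t=0$ this is contained in Section 2. Near $t=0$, for large $C$ the functions $(1\pm Ct)^\omega u_0$ are a supersolution and a subsolution. So $k_-^\omega u_0\le u(h)\le k_+^\omega u_0$, where $k_\pm=1\pm Ch$. By comparison,

$$k_-^\omega\, u(t/k_-)\le u(t+h)\le k_+^\omega\, u(t/k_+).$$

Letting $h\to0$ gives $|u_t|\le C(\omega u-tu_t)$. This proves (7.2) for small $t$.

Next, test $\partial_s\hat v^p=\Delta\hat v+\omega\hat v^p$ with $\hat v$. This gives $\int_j^{j+1}|\hat v|_1^2\,ds=|S|_1^2+O(\varepsilon)$. Also $\int\nabla\hat v\cdot\nabla S=\omega\int\hat vS^p=|S|_1^2+O(\varepsilon)$. So there is $s_1\in[j,j+1]$ with $|\hat v(s_1)-S|_1=O(\sqrt\varepsilon)$. From $-\Delta\hat w=\hat v^p$ we also have $|\omega\hat w(s_1)-S|_1=O(\varepsilon)$. These constants do not depend on $u_0$ or $j$.

Let $t_1=T(1-e^{-s_1})$. The function

$$\chi=t_1v(t_1)+\omega w(t_1)$$

is a positive combination of $\hat v(s_1)$ and $\omega\hat w(s_1)$. Since $S\in E_+$, we get $Q(\chi)>0$ if $\varepsilon(S)$ is small.

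**Step 5: leaving the cone.** Fix $t_2\in(t_1,T)$ and consider the linearized equation $\psi_t=mu^{m-1}\Delta\psi$ on $[0,t_2]$. In the Hilbert space $H_0^1$ it is generated by the symmetric forms

$$B_t(\psi,\psi')=m\int u^{m-1}\Delta\psi\,\Delta\psi'.$$

By (7.2), these forms are uniformly coercive on the common domain $\{\psi\in H_0^1:\int d^{1-p}|\Delta\psi|^2<\infty\}$. They are $C^1$ in $t$, with $|\partial_tB_t(\psi,\psi)|\le CB_t(\psi,\psi)$.

Evolution equations generated by such forms have the backward uniqueness property [LM]. The adjoint equation is of the same kind after time reversal, so its solution operator is injective. Hence $\psi(0)\mapsto\psi(t_1)$ has dense range in $H_0^1$. This remains true if we restrict to the dense set of data $\psi(0)=G_\Omega g$ with $g\in C_c^\infty(\Omega)$.

Since $\dim E_+\ge2$, there is a nonzero $e\in E_+$ orthogonal to $\chi_+$. Then $Q$ is positive definite on the plane spanned by $e$ and $\chi$. Choose $g$ with $\psi(t_1)$ so close to $e$ that

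$$Q(\psi(t_1)-c\chi)>0\qquad\text{for all }c\in\mathbb R. \tag{7.3}$$

For small $h>0$ the datum $u_0+hg$ lies in $\mathcal B(S,j)$. Let $u^h,w^h,T_h$ be its solution, potential and extinction time. Comparison with $k_\pm^\omega u(t/k_\pm)$, where $k_\pm=1\pm C'h$, together with (7.2), gives $T_h=T+O(h)$ and $u^h=(1+O(h))u$ on $[0,t_2]$.

Thus $(w^h-w)/h$ solves the linearized equation with datum $G_\Omega g$ and an error $O(h)v$. By the energy estimate it converges to $\psi$ in $C([0,t_2];H_0^1)$.

Along a subsequence, $(T_h-T)/(hT)\to c$ for some $c$. Since $\hat w^h(s_1)=(T_he^{-s_1})^{-\omega}w^h(t_1T_h/T)$, we obtain

$$\frac{\hat w^h(s_1)-\hat w(s_1)}h\to(T-t_1)^{-\omega}\big(\psi(t_1)-c\chi\big)\quad\text{in }H_0^1.$$

By (7.1), $Q\le0$ on the left side. This contradicts (7.3). ∎
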